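\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{TheoremA}{Theorem}
\renewcommand{\theTheoremA}{\Alph{TheoremA}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\CP{\C P}
\def\ce{\mathcal{E}}
\def\cl{\mathcal{L}}
\def\cm{\mathcal{M}}
\def\pp{\partial}
\def\Ind{\operatorname{Ind}}
\def\ev{\operatorname{ev}}
\def\ch{\operatorname{ch}}
\def\id{\operatorname{id}}
\def\GL{\operatorname{GL}}
\def\Aut{\operatorname{Aut}}
\def\diag{\operatorname{diag}}
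\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{Exotic tori beyond the disk potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that monotone Lagrangian tori in symplectic vector spaces are not classified by their counts of holomorphic disks. For $n\geqslant 8$, the space $\C^n$ contains infinitely many monotone tori which are Lagrangian isotopic to the Clifford torus, have the disk potential and the displacement energy germ of the Chekanov torus, and are pairwise distinct up to symplectomorphisms. Two distinct, Lagrangian isotopic monotone tori with the same potential exist already in $\C^4$.

The tori are distinguished by the framed bordism classes of their moduli spaces of Maslov two disks. The difference is detected by the elements $\nu^2$ and $\eta$ of the stable homotopy groups of spheres.
\end{abstract}

\maketitle

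\section{Introduction}

How much of a monotone Lagrangian torus is remembered by the number of holomorphic disks it bounds? We prove that in high dimensions infinitely many distinct tori can share all these numbers, and that what separates them is stable homotopy theory.

\subsection{Monotone tori in symplectic vector spaces}
Let $S^1(a)\subset\C$ be the boundary of the round disk $D(a)$ of area $a$, and let $T(a)=S^1(a)^n\subset\C^n$ be the Clifford torus. A Lagrangian torus $L\subset\C^n$ is \emph{monotone of size $a$} if its area class is $\frac a2\mu$, where $\mu$ is the Maslov class. We call $L$ and $L'$ \emph{distinct}, and write $L\ncong L'$, if no ambient symplectomorphism maps one to the other. Following Brendel~\cite{Bre}, we call them \emph{area-equivalent}, and write $L\sim L'$, if they are joined by a Lagrangian isotopy which identifies the area classes of its endpoints. No soft invariant separates area-equivalent tori.

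Two hard invariants have driven the subject. The \emph{displacement energy germ} $\ce_L$ goes back to Chekanov~\cite{Che}. It assigns to a small class $b\in H^1(L;\R)$ the displacement energy of the deformation of $L$ with flux $b$. The \emph{disk potential}
\[
W_L=\sum_{\mu(\beta)=2} n_\beta\, x^\beta, \qquad \beta\in H_1(L),
\]
goes back to Eliashberg--Polterovich~\cite{EP}. Here $n_\beta$ is the signed number of holomorphic disks in the class $\beta$ through a generic point of $L$. For the Chekanov torus in $\C^n$, the potential is a single monomial and the germ is affine linear.

Auroux~\cite{Aur15} used the potential to find infinitely many monotone tori in $\C^3$. Brendel~\cite{Bre} used the germ to find infinitely many tori in every open subset of a geometrically bounded manifold of dimension at least six. The tori of \cite{CS,Via,GM,PT,CHW,BP} are likewise told apart by these invariants or by close relatives of them; see~\cite{PS} for a survey. These examples suggest that monotone tori are governed by Laurent polynomials, polytopes and their mutations, and \cite[\S5.1]{Bre} proposes a correspondence with torus fibrations over the polytope read off from $\ce_L$. One is led to the following question.

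\begin{question}\label{q:main}
Can two area-equivalent monotone tori in $\C^n$ with the same disk potential be distinct?
\end{question}

To our knowledge no example was known. Our main result gives infinitely many, with the simplest possible potential.

\begin{TheoremA}\label{thm:A}
Let $n\geqslant 8$ and $a>0$. There are monotone Lagrangian tori $L_0,L_1,L_2,\ldots\subset\C^n$, each with a Maslov two class $\beta_0\in H_1(L_k)$, such that
\begin{enumerate}
\item $L_k\sim T(a)$;
\item $W_{L_k}=\pm x^{\beta_0}$ and $\ce_{L_k}(b)=a+\langle b,\beta_0\rangle$;
\item $L_k\ncong L_l$ for $k\neq l$.
\end{enumerate}
\end{TheoremA}

For \emph{every} compatible almost complex structure, $L_k$ bounds holomorphic disks in $k$ further Maslov two classes. These disks lie outside the Newton polytope of $W_{L_k}$ and their algebraic count is zero, but they cannot be removed. The phenomenon spreads to every potential after stabilization.

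\begin{corollary}\label{cor:prod}
Let $L'\subset\C^{n'}$ be any monotone torus of size $a$. The tori $L'\times L_k\subset\C^{n'+n}$ are area-equivalent, have potential $W_{L'}\pm x^{\beta_0}$, and are pairwise distinct.
\end{corollary}

A second construction answers Question~\ref{q:main} from real dimension eight on.

\begin{TheoremA}\label{thm:B}
Let $n\geqslant4$ and $a>0$. There are monotone tori $L,L'\subset\C^n$ with $L\sim L'\sim T(a)$ and $W_L=W_{L'}$, but $L\ncong L'$.
\end{TheoremA}

\subsection{Tori in general symplectic manifolds}
The tori of Theorem~\ref{thm:A} give local exotic tori which the invariant of~\cite{Bre} does not see. The following applies, for example, to $\CP^n$ and to all closed aspherical manifolds.

\begin{TheoremA}\label{thm:C}
Let $(X,\omega)$ be closed of dimension $2n\geqslant16$. Suppose that $\omega(\pi_2(X))$ is discrete and that $\pi_j(X)=0$ for $3\leqslant j\leqslant n+3$. Then every non-empty open subset of $X$ contains arbitrarily large finite sets of area-equivalent tori which have the same displacement energy germ and are pairwise distinct in $X$.
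\end{TheoremA}

\subsection{The invariant}
The number $n_\beta$ is the degree of the evaluation map $\cm_\beta\to L$, where $\cm_\beta$ is the moduli space of disks with a boundary marked point. This is a closed $n$-manifold, and its stable tangent bundle is an index bundle pulled back from the space of all smooth disks. We keep its whole bordism class with this structure, and call $\beta$ \emph{essential} if the class is non-zero. The torus $L_k$ has exactly $k+1$ essential classes.

Framings of moduli spaces of disks were used by Abouzaid~\cite{Abo} and Ekholm--Smith~\cite{ES} to exclude Lagrangian embeddings and immersions, and they underlie the Floer homotopy theory of \cite{PoS,Bon}. Fukaya~\cite{Fuk} viewed moduli spaces of disks as chains in the loop space. Dimitroglou Rizell--Evans~\cite{DE} used Maslov two moduli spaces to prove smooth unknottedness results. Given this work the invariant is natural. Our contribution is to construct tori on which it carries more information than the potential.

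\subsection{Key ideas: construction}
Our tori are small circle bundles over immersed Lagrangian tori in $\C^{n-1}$, as in Audin--Lalonde--Polterovich~\cite{ALP}. The circle bounds the disks in the class $\beta_0$. Two further ideas enter.

First, we use a non-compact monotone Lagrangian in $\C^6$, one of the quadric examples of Mironov~\cite{Mir}. Its Maslov two disks form a compact family whose boundaries sweep out only a submanifold of codimension two. The $h$-principle lets us insert tiny copies of this model into an immersed torus. The new disks miss a generic point, so the potential does not change.

Second, the framing of these disks depends on how the Gauss map is extended over the rest of the torus, and the $h$-principle lets us prescribe this extension. We compare four extensions. The alternating sum of the four resulting bordism classes is $\nu^2\neq0$, so one of them is non-zero. We never need to know which one.

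Theorem~\ref{thm:B} uses the second idea alone. We twist the framing on one of two families of disks which contribute to the same coefficient of the potential.

\subsection{Structure of the paper}
Section~\ref{sec:inv} defines the invariant and computes how framings change. Section~\ref{sec:circle} treats circle bundles over immersed Lagrangians. Section~\ref{sec:proofs} contains the constructions and the proofs of the theorems, and Section~\ref{sec:q} lists open questions.

\section{Bordism classes of disks}\label{sec:inv}

\subsection{Definition}
Let $X$ be $\C^n$ or a closed symplectic $2n$-manifold. Let $L\subset X$ be a Lagrangian torus and $a>0$ a number with
\begin{equation}\label{eq:periods}
\omega(\pi_2(X,L))\subset a\Z,\qquad a\notin\omega(\pi_2(X)).
\end{equation}
This holds for monotone tori of size $a$ in $\C^n$. Almost complex structures are compatible with $\omega$, and on $\C^n$ they are standard outside a compact set.

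Let $D$ be the closed unit disk. Let $B$ be a component of the space of smooth maps $u\colon(D,\pp D)\to(X,L)$, consisting of maps of area $a$ and Maslov index two. The choice of a complex structure and a Cauchy--Riemann operator on the pair $(u^*TX,u^*TL)$ is contractible. These operators therefore define a virtual index bundle $\Ind$ of rank $n+2$ over $B$. Let $\Omega(B)$ be the bordism group of closed $n$-manifolds $M$ with a map to $B$ and a stable isomorphism between $TM\oplus\R^2$ and the pull-back of $\Ind$.

Let $\cm_B$ be the space of $J$-holomorphic maps in $B$ modulo the group $\Aut(D,1)$ of automorphisms fixing $1$, and put $\ev[u]=u(1)$. This group is contractible and two-dimensional, so $\cm_B$ lifts to $B$, uniquely up to homotopy. If all these disks are regular, then $T\cm_B\oplus\R^2$ is the kernel bundle of the linearized operators.

\begin{proposition}\label{prop:inv}
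The class $[\cm_B]\in\Omega(B)$ is independent of the regular $J$. A symplectomorphism $\phi$ of $X$ induces an isomorphism $\Omega(B)\to\Omega(\phi B)$ taking $[\cm_B]$ to $[\cm_{\phi B}]$.
\end{proposition}

\begin{proof}
By \eqref{eq:periods}, non-constant disks have area at least $a$ and non-constant spheres have area at least $2a$. Hence there is no bubbling in $B$, even in families, and all holomorphic disks in $B$ are simple by~\cite{Laz}. So a generic $J$ is regular, and a generic path between two regular structures gives a compact cobordism with the required structure. For the second claim, push $J$ forward by $\phi$. If $X=\C^n$, first replace $\phi$ by a compactly supported symplectomorphism which agrees with it on a ball containing $L$.
\end{proof}

\begin{definition}
The component $B$ is \emph{essential} if $[\cm_B]\neq0$.
\end{definition}

The number of essential components is thus an invariant of $L$. An essential component contains $J$-holomorphic disks for every $J$, since an empty moduli space is regular.

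\subsection{Framings}\label{ssec:framings}
Let $X=\C^n$. The components $B_\beta$ are indexed by classes $\beta\in H_1(L)$, and we write $\cm_\beta$ for the moduli spaces. Restriction to the boundary is a homotopy equivalence $\pp$ from $B_\beta$ to a component $\cl_\beta$ of the free loop space of $L$.

For a family $\gamma$ of loops in $U(n)/O(n)$, let $\Ind(\gamma)$ be the index bundle of $\bar\pp$ on $D$ with boundary conditions $\gamma$. The trivialization of $T\C^n$ identifies $\Ind$ with $\Ind(G\circ\pp)$, where $G$ is the Gauss map of $L$. Homotopies of families induce isomorphisms of index bundles. Hence $[\cm_\beta]$ can be computed in any region containing $L$ and the disks, using any trivialization of its tangent bundle which is homotopic to the standard one.

Suppose we are given coordinates $\theta_1,\ldots,\theta_n\in\R/2\pi\Z$ on $L$ and a homotopy from $G$ to
\[
G_0=\diag(e^{i\theta_1},1,\ldots,1,e^{i\theta_n})\,\R^n .
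\]
The space $\cl_\beta$ retracts onto the affine loops. Along these, the boundary conditions given by $G_0$ differ from each other by constant diagonal matrices, which trivializes $\Ind(G_0\circ\pp)$. The homotopy then trivializes $\Ind$, and so it gives a stable framing of $\cm_\beta$. For a smooth map $\pi\colon L\to T^k$, passing to a regular fibre of $\pi\circ\ev$ defines a homomorphism
\begin{equation}\label{eq:cut}
\Omega(B_\beta)\longrightarrow\pi^s_{n-k}
\end{equation}
to the framed bordism group. For $\pi=\id$ it sends $[\cm_\beta]$ to $\pm n_\beta$.

\subsection{Twisting framings}
Let $Z$ be a closed manifold. Recall that stable automorphisms of a bundle over $Z$ are classified by $[Z,O]$. Clutching identifies this group with the subgroup of $KO(Z\times S^1)$ of classes which vanish on $Z\times\{0\}$.

\begin{lemma}\label{lem:twist}
Let $\gamma$ be a family of loops parametrized by $Z$, and let $g\colon Z\times S^1_t\times S^1_\zeta\to U(n)$ be equal to $1$ for $t=0$. The automorphism of $\Ind(\gamma)$ induced by the self-homotopy $t\mapsto g_t\gamma$ is the realification of a class $\mathfrak b(g)\in KU(Z\times S^1_t)$. This class is additive in $g$, and
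\[
\ch\mathfrak b(g)=\pm\int_{S^1_\zeta}\ch(g).
\]
\end{lemma}

\begin{proof}
The automorphism is the clutching function of $\Ind(g\gamma)-\Ind(\gamma)$ over $Z\times S^1_t$. Let $E_g$ be the family of bundles on $\CP^1$ clutched by $g$. The pair $(\C^n,g\gamma)$ is the connected sum of $(\C^n,\gamma)$ and $E_g$. By linear gluing \cite[\S8.1]{FOOO}, the difference of indices is the realification of $\mathfrak b(g)=\Ind_\C(E_g)-\C^n$. By Atiyah~\cite{Ati}, the map $\mathfrak b$ is, up to sign, the inverse of the Bott map. This gives the remaining claims.
\end{proof}

\begin{lemma}\label{lem:nu}
Let $N$ be a closed connected stably framed $6$-manifold. Let $p_1,p_2\colon N\to S^3$ be maps such that $p_1\wedge p_2\colon N\to S^6$ has degree $\pm1$. Let $f_i\colon N\to SO$ be the composition of $p_i$ with a generator of $\pi_3(SO)$. Then one of the four framings obtained by twisting with $f_1^{\epsilon_1}f_2^{\epsilon_2}$, where $\epsilon_i\in\{0,1\}$, is not null-bordant.
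\end{lemma}

\begin{proof}
The framing defines a fundamental class in $\pi_6^s(N_+)$. The bordism class of the framing twisted by $f$ is the evaluation, on this class, of the unit $J(f)$ in the stable cohomotopy ring $\pi^0_s(N_+)$. The $J$-homomorphism is multiplicative, and it maps $\pi_3(SO)$ onto $\pi_3^s=\Z/24$. So $J(f_i)=1+p_i^*\nu_i$ for generators $\nu_i$ of $\pi_3^s$. The alternating sum of the four bordism classes is therefore the evaluation of $p_1^*\nu_1\cdot p_2^*\nu_2$, which is $\pm\nu_1\nu_2$. This is the non-zero element $\nu^2$ of $\pi_6^s=\Z/2$, see~\cite{Tod}.
\end{proof}

\section{Circle bundles over immersed Lagrangians}\label{sec:circle}

From now on $m=n-1$, and $\lambda=\frac12\sum\Im(\bar z_j\,dz_j)$ is the standard primitive of $\omega$. For a Lagrangian immersion $f\colon K\to\C^m$, let $Df\colon TK\otimes\C\to\C^m$ be its complexified differential. We use the $h$-principle of Gromov and Lees \cite[Chapter 16]{EM} in two forms. First, two Lagrangian immersions with homotopic $Df$ are regularly homotopic through Lagrangian immersions. Second, every bundle isomorphism $TK\otimes\C\to\C^m$ is homotopic to $Df$ for an exact Lagrangian immersion $f$. The latter also holds relative to a closed set near which the isomorphism already comes from an exact Lagrangian immersion.

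\begin{lemma}\label{lem:thick}
Let $Z\subset\C^m\times\R$ be compact. Suppose that near each of its points, $Z$ lies in the graph of a smooth function on $\C^m$. Then $Z$ lies in a hypersurface $U$ on which the projection $\iota\colon U\to\C^m$ is a local diffeomorphism. There is an exact symplectic embedding $\Phi$ of a neighbourhood of $Z\times\{0\}$ in $(U,\iota^*\omega)\times\C$ into $\C^n$, and $d\Phi$ is homotopic to $d\iota\oplus\id$.

If $Z$ lies in $\C^m\times\{0\}$ near a compact subset $\Gamma\subset Z$, we may arrange that near $\Gamma$ we have $U=\C^m\times\{0\}$ and $\Phi=\id$, and that the homotopy is constant there.
\end{lemma}

\begin{proof}
Let $t$ be the coordinate on $\R$. Patch the local defining functions $t-h_i$ of the graphs by a partition of unity, using the function $t$ near $\Gamma$. The result vanishes on $Z$ and has $t$-derivative $1$ there. Let $U$ be its zero set near $Z$.

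Put $h=t|_U$, and let $\phi^s$ be the flow of the vector field $V$ with $\iota^*\omega(V,\cdot)=dh$. Define
\[
\Phi(p,z)=\bigl(\iota(\phi^{\Im z}(p)),\ h(p)+z\bigr).
\]
The first component pulls $\omega$ back to $\iota^*\omega+d\Im z\wedge dh$. The second pulls it back to $d\Re z\wedge d\Im z+dh\wedge d\Im z$. So $\Phi$ is symplectic. On $U\times\{0\}$ it is the inclusion of $U$, along which $\lambda=\iota^*\lambda$. Hence $\Phi$ is an exact embedding near $Z\times\{0\}$. Scaling $h$ to zero gives the homotopy.
\end{proof}

The lemma applies to the graph of $(f,h)$, where $f$ is a Lagrangian immersion of a closed manifold with finitely many double points and $h$ is a function separating them. In this case $U$ is a Weinstein neighbourhood.

On $T^m$, with its standard trivialization, put $\sigma=\diag(e^{i\theta_1},1,\ldots,1)$.

\begin{lemma}\label{lem:isotopy}
Let $K\subset U$ be a Lagrangian torus such that $K\times D(a)$ lies in the domain of $\Phi$. Suppose that $D(\iota|_K)$ is homotopic to $\sigma$, and that $L=\Phi(K\times S^1(a))$ is monotone of size $a$. Then $L\sim T(a)$.
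\end{lemma}

\begin{proof}
Block sum and product of unitary matrices are homotopic. So in suitable linear coordinates, the complexified differential of the Clifford torus in $\C^m$ is homotopic to $\sigma$. By the $h$-principle, there is a regular homotopy $f_s$ of Lagrangian immersions from $\iota|_K$ to this Clifford torus.

The maps $(f_s,(1-s)h)\colon K\to\C^m\times\R\subset\C^n$ are isotropic immersions with trivialized symplectic normal bundle, and they are embeddings for $s=0,1$. Since $2m+1<2n$, a generic isotropic perturbation fixing the endpoints makes all of them embeddings. By the isotropic neighbourhood theorem, their normal circle bundles of small area $\delta$ form a Lagrangian isotopy from $\Phi(K\times S^1(\delta))$ to a product torus.

Varying the radii of the circles at both ends joins $L$ to $T(a)$. The isotopy preserves the Maslov class, and both endpoints are monotone of size $a$. So it identifies their area classes.
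\end{proof}

\section{Constructions and proofs}\label{sec:proofs}

Until \S\ref{ssec:proofB} we assume $n\geqslant8$ and write $m=6+r$ with $r\geqslant1$.

\subsection{The local model}
For $c\geqslant0$, define $j_c\colon S^1\times S^3\times\C\to\C^2\times\C^2\times\C\times\C$ by
\begin{equation}\label{eq:model}
j_c(\varphi,q,w)=(e^{i\varphi}v,\ \bar v,\ e^{-i\varphi}w,\ \bar w),\qquad v=\sqrt{c+|w|^2}\;q .
\end{equation}
Here $S^1=\R/2\pi\Z$ and $S^3\subset\C^2$ is the unit sphere. We have
\[
j_c^*\lambda=\tfrac12(|v|^2-|w|^2)\,d\varphi=\tfrac c2\,d\varphi .
\]
For $c>0$, the map $j_c$ is a Lagrangian embedding, and we denote its image by $\Lambda_c$. The map $j_0$ collapses the \emph{core} $\{w=0\}$ to the origin and is an exact Lagrangian embedding elsewhere.

We identify $\CP^1$ with the space of orthogonal projections $\Pi$ of $\C^2$ onto lines, and put $\Pi^\perp=1-\Pi$.

\begin{lemma}\label{lem:model}
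The holomorphic disks of area $\pi c$ with boundary on $\Lambda_c$ are regular. Modulo $\Aut(D,1)$ they are parametrized by $(\varphi_0,q,\Pi)\in S^1\times S^3\times\CP^1$. Their boundaries are the following loops in the core:
\begin{equation}\label{eq:loops}
\zeta\longmapsto\bigl(\varphi_0+\arg\zeta,\ (\Pi+\bar\zeta\,\Pi^\perp)q,\ 0\bigr),\qquad\zeta\in\pp D.
\end{equation}
\end{lemma}

\begin{proof}
Let $(z_1,z_2,z_3,z_4)$ be such a disk. Then $\varphi$ has winding number one along its boundary. The holomorphic function $z_3z_4$ has boundary values $e^{-i\varphi}|w|^2$. These lie in a loop of real lines of Maslov index $-2$, so the function vanishes. Hence $w=0$ on $\pp D$, and $z_3=z_4=0$.

The bilinear product $z_1\cdot z_2$ has boundary values $ce^{i\varphi}$, so it is $c$ times an automorphism of $D$. After a unique reparametrization in $\Aut(D,1)$, it equals $ce^{i\varphi_0}\zeta$. The boundary condition now reads
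\[
z_1=e^{i\varphi_0}\zeta\,\bar z_2,\qquad |z_2|^2=c .
\]
Comparing Fourier coefficients gives $z_2=A_0+A_1\zeta$, where $A_0\perp A_1$ and $|A_0|^2+|A_1|^2=c$. Conversely, every such pair gives a disk. The formula $(\bar A_0,\bar A_1)=\sqrt c\,(\Pi q,\Pi^\perp q)$ identifies these pairs with $S^3\times\CP^1$, and it yields \eqref{eq:loops}.

The linearized problem splits into a part in $\C^4$ and a part in the $(z_3,z_4)$-directions. The second part has boundary condition $z_3=e^{-i\varphi}\bar z_4$. It has index $2-2=0$, and it is injective by the argument above, so it is surjective. The first part is the linearization for the core, viewed as a Lagrangian in $\C^4$. The core is an orbit of the linear action $(z_1,z_2)\mapsto(e^{i\varphi}Mz_1,\bar Mz_2)$ of $U(1)\times U(2)$. Holomorphic disks with boundary on such a homogeneous Lagrangian are regular \cite[\S3]{EL}.
\end{proof}

\begin{lemma}\label{lem:degree}
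Let $\xi_j$ generate $H^j(S^j)$, and let $d\zeta$ generate $H^1(S^1)$. The map $S^3\times\CP^1\times S^1\to S^3$ given by $(q,\Pi,\zeta)\mapsto(\Pi+\bar\zeta\,\Pi^\perp)q$ pulls $\xi_3$ back to $\xi_3\pm\xi_2\,d\zeta$.
\end{lemma}

\begin{proof}
For $\zeta=1$ the map is the projection to $S^3$. Now fix $q$. A point $q'\neq q$ has exactly one preimage $(\Pi,\zeta)$. Indeed, $\Pi^\perp$ must project onto the line spanned by $q'-q$. Then $\Pi q=\Pi q'$, and $\zeta$ is determined by $\bar\zeta\,\Pi^\perp q=\Pi^\perp q'$. So the restriction to $\CP^1\times S^1$ has degree $\pm1$.
\end{proof}

\subsection{Inserting the model into a torus}
Let $K=T^m$, and let $S\subset H_1(K)=\Z^m$ be a finite set of classes of the form $\beta=(1,\beta')$. For small $\rho>0$, put
\[
A=S^1\times S^3\times\{|w|\leqslant\rho\}\times T^r,
\]
with coordinates $(\varphi,q,w,s)$. For each $\beta\in S$, embed $A$ into $K=S^1\times T^{m-1}$ by
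\begin{equation}\label{eq:tube}
(\varphi,q,w,s)\longmapsto\bigl(\varphi,\ p_\beta+\varphi\beta'+(\delta e^{\Re w}q,\ \delta\Im w,\ s)\bigr).
\end{equation}
For generic points $p_\beta\in T^{m-1}$ and small $\delta$, the images $A_\beta$ are disjoint. We identify $A_\beta$ with $A$ and denote its core $\{w=0\}$ by $C_\beta$. On $A_\beta$ we have $\theta_1=\varphi$, and the $\varphi$-circle has class $\beta$.

Let $E=\C^6\times T^*T^r$. We regard $j_c$ as a map $A\to E$ by taking its product with the zero section. A product of figure-eight curves enclosing area zero is an exact Lagrangian immersion $T^r\to\C^r$ with null-homotopic complexified differential. It can be perturbed to have finitely many double points. Apply Lemma~\ref{lem:thick} to it and take the product with $\C^5$. After translations, we obtain exact symplectic embeddings $\chi_\beta$ of a neighbourhood of $\{0\}\times T^r\subset E$ into $\C^m$. They have disjoint images, and their differentials are homotopic to the standard trivialization. Put $\Gamma_\beta=\chi_\beta(\{0\}\times T^r)$. We take $\rho$ and $c$ small enough for $\chi_\beta j_c$ to be defined on $A_\beta$.

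\begin{lemma}\label{lem:formal}
For $c>0$, the map $D(\chi_\beta j_c)\colon C_\beta\to\GL(m;\C)$ is homotopic to $\sigma$.
\end{lemma}

\begin{proof}
Up to homotopy, both maps are pulled back from $S^1\times S^3$, and we may ignore $\chi_\beta$ and the factor $T^r$. Since $\pi_4(U(m))=0$, it suffices to compare them on $S^1$ and on $S^3$.

The map $j_c(\varphi,\cdot)$ is the composition of $j_c(0,\cdot)$ with a unitary matrix of determinant $e^{i\varphi}$, while the differential of \eqref{eq:tube} does not depend on $\varphi$. So the two maps agree on $S^1$ up to homotopy.

For $\varphi=0$, the map $j_c$ takes values in the Lagrangian subspace $\{(v,\bar v,w,\bar w)\}\cong\R^4\times\R^2$. Along the core, its differential sends $TS^3\oplus\R^2$ to this subspace in the standard way. It sends $\pp_\varphi$ to
\[
(iv,0,0,0)=\tfrac i2\,(v,\bar v,0,0)+\tfrac12\,(iv,\overline{iv},0,0).
\]
The last term is tangent to the sphere. Hence $Dj_c$ is homotopic to the complexification of the standard isomorphism $TS^3\oplus\R^3\to\R^6$, which sends one trivial summand to the outer normal of $S^3$. The differential of \eqref{eq:tube} is the same isomorphism, up to constant automorphisms of $\R^3$ and of the target. Since $\GL(k;\C)$ is connected, $Dj_c$ is null-homotopic on $S^3$ with respect to the trivialization of $TK$. So is $\sigma$.
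\end{proof}

Fix such a homotopy $H_\beta$. It serves for all small $c>0$, since varying $c$ gives a preferred homotopy between the differentials. Let
\[
\kappa\colon S^1\times S^3\times S^1\to S^5\to U(m)
\]
be the smash product map followed by a generator of $\pi_5(U(m))=\Z$. Define two loops of maps $C_\beta\to U(m)$ by
\[
g_1=\kappa(\varphi,q,t),\qquad g_2=\kappa(s_1,q,t),\qquad t\in S^1 .
\]
For $\epsilon_\beta=(\epsilon_1,\epsilon_2)\in\{0,1\}^2$, let $H_\beta^{\epsilon_\beta}$ be the homotopy $H_\beta$ followed by the loop $g_1^{\epsilon_1}g_2^{\epsilon_2}\sigma$.

\begin{proposition}\label{prop:imm}
For each choice of $\epsilon=(\epsilon_\beta)_{\beta\in S}$ there are Lagrangian immersions $f_c\colon K\to\C^m$, defined for small $c>0$, with the following properties.
\begin{enumerate}
\item $f_c=\chi_\beta j_c$ on $\{|w|\leqslant\rho/2\}\subset A_\beta$.
\item As $c\to0$, the maps $f_c$ converge uniformly to a map $f_0$, and smoothly away from the cores. On the complement of the cores, $f_0$ is a Lagrangian immersion with finitely many double points which avoids all the $\Gamma_\beta$.
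\item $f_c^*\lambda$ is cohomologous to $\frac c2\,d\theta_1$.
\item $Df_c$ is homotopic to $\sigma$ by a homotopy which restricts to $H_\beta^{\epsilon_\beta}$ on each $C_\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a small function $c(w)\geqslant0$ which is positive at $w=0$ and supported in $\{|w|<\rho/2\}$. At a point of $A_\beta$, let $F$ be the value of $D(\chi_\beta j_c)$ for the parameter $c=c(w)$. This is an isomorphism everywhere on $A_\beta$, and it equals $D(\chi_\beta j_0)$ for $|w|\geqslant\rho/2$. The tube $A_\beta$ deformation retracts onto $C_\beta$. So by homotopy extension, $F$ extends to all of $K$ in such a way that it is homotopic to $\sigma$ by a homotopy extending the $H_\beta^{\epsilon_\beta}$.

The relative $h$-principle extends the maps $\chi_\beta j_0$ to a map $f_0\colon K\to\C^m$ which is an exact Lagrangian immersion off the cores. Outside the tubes, $Df_0$ is homotopic to $F$ relative to the boundary. A small exact perturbation outside the tubes makes the double points transverse. It also makes $f_0$ avoid the $\Gamma_\beta$ off the cores, since $r+m<2m$. The double points then stay away from the cores, so there are finitely many.

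Choose a Weinstein chart for the immersion $f_0$ over the complement of the sets $\{|w|<\rho/4\}$. On the collar $\{\rho/2\leqslant|w|\leqslant\rho\}$, the Lagrangian $\chi_\beta j_c$ is, up to a small reparametrization, the graph of a closed form. This form is $\frac c2\,d\theta_1+dk_c$, where $k_c$ tends smoothly to zero. Cut off $k_c$ in the collar, and continue by the graph of $\frac c2\,d\theta_1$ over the rest of $K$. This defines $f_c$, and (1) and (2) hold. Property (3) holds because the cores have codimension two, so that their complement carries $H_1(K)$.

For (4), deform the constant parameter $c$ linearly to $c(w)$ on $\{|w|\leqslant\rho/2\}$, and use $Df_{c'}$ with $c\geqslant c'\geqslant0$ elsewhere. On the cores this only varies the positive parameter. Then apply the homotopies to $F$ and from $F$ to $\sigma$.
\end{proof}

\subsection{The tori and their disks}\label{ssec:tori}
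Choose a function $h\colon K\to\R$ which vanishes near the cores and separates the double points of $f_0$. Apply Lemma~\ref{lem:thick} to $Z=(f_0,h)(K)$ and $\Gamma=\bigcup_\beta\Gamma_\beta\times\{0\}$. For small $c>0$, the immersion $f_c$ lifts through $\iota$ to a map $K\to U$ close to $(f_0,h)$. This lift is an embedding, by (1) near the cores and by (2) elsewhere. Denote its image by $K_c$, and set
\[
L=\Phi\bigl(K_c\times S^1(a)\bigr)\subset\C^n,\qquad a=\pi c .
\]
Let $\theta_n$ be the argument of the tangent vector of $S^1(a)$, and let $\beta_0$ be the class of this circle. By (3) and (4), the area class of $L$ is $\frac a{2\pi}(d\theta_1+d\theta_n)$ and its Maslov class is $\frac1\pi(d\theta_1+d\theta_n)$. So $L$ is monotone of size $a$, and $L\sim T(a)$ by Lemma~\ref{lem:isotopy}.

Let $J_U$ be a compatible almost complex structure on $U$ which, in the charts $\chi_\beta$, is the standard structure of $E$ near each $\Gamma_\beta$. Let $J$ be a structure on $\C^n$ which equals $\Phi_*(J_U\oplus i)$ near $Z$. Neither depends on $c$.

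\begin{proposition}\label{prop:disks}
For small $c$, all Maslov two $J$-holomorphic disks with boundary on $L$ are regular, and they lie in the classes $\beta_0$ and $\beta\in S$. The map $\ev\colon\cm_{\beta_0}\to L$ is a diffeomorphism. For $\beta\in S$ we have
\[
\cm_\beta=S^1\times S^3\times\CP^1\times T^r\times S^1(a),
\]
and its elements are the disks of Lemma~\ref{lem:model} in the chart $\chi_\beta$, times constants.
\end{proposition}

\begin{proof}
These disks have area $\pi c$, and $L$ converges to $Z$ as $c\to0$. By the monotonicity lemma~\cite{Sik}, for small $c$ they stay in the region where $J$ is a product. So each is a pair $(u_1,u_2)$ of disks with boundaries on $K_c$ and $S^1(a)$. Both have area in $a\Z$, hence one of them is constant. If $u_1$ is constant, we obtain the standard regular family in the class $\beta_0$.

Suppose that $u_2$ is constant. Outside any fixed neighbourhood of $\Gamma$, the Lagrangians $K_c$ converge smoothly. There the monotonicity lemma for disks with Lagrangian boundary~\cite{Sik} holds with constants independent of $c$. A non-constant disk meeting this region thus has area bounded below independently of $c$. So for small $c$, the disk $u_1$ lies in the neighbourhood of some $\Gamma_\beta$ on which $J_U$ is standard. Its $T^*T^r$-component has area zero and is constant. Its $\C^6$-component is given by Lemma~\ref{lem:model}.

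Conversely, the disks of that lemma lie within distance $O(\sqrt c)$ of $\Gamma_\beta$, so all of them occur. Regularity follows from the same lemma and the regularity of constant disks.
\end{proof}

For $\beta\in S$, the image of $\cm_\beta$ under $\ev$ has codimension two, so $n_\beta=0$. Hence $W_L=\pm x^{\beta_0}$.

\begin{proposition}\label{prop:essential}
For small $c$ and a suitable choice of $\epsilon$, every $\beta\in S$ is essential.
\end{proposition}

\begin{proof}
Take $c$ so small that Proposition~\ref{prop:disks} holds for all of the finitely many choices of $\epsilon$, and fix $\beta\in S$. Near $\Gamma_\beta$ we have $\Phi=\id$. So the disks in $\cm_\beta$, their linearized operators, and the Gauss map along their boundaries do not depend on $\epsilon$.

Lemma~\ref{lem:thick} and Proposition~\ref{prop:imm}(4) give a homotopy from the Gauss map of $L$ to $G_0$, and hence a framing of $\cm_\beta$. The boundaries of the disks lie in $C_\beta\times S^1(a)$, where this homotopy is given by $H_\beta^{\epsilon_\beta}$. So the framing depends only on $\epsilon_\beta$.

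Apply \eqref{eq:cut} to the map $\pi\colon L\to T^{n-6}$ which forgets $\theta_2,\ldots,\theta_7$. By \eqref{eq:tube}, the map $\pi\circ\ev$ is a submersion. Its fibre with $\varphi_0=0$ is
\[
N=S^3\times\CP^1\times S^1,\qquad\text{with coordinates }(q,\Pi,s_1).
\]
We compute how the framing of $N$ depends on $\epsilon_\beta$. The Chern character of a generator of $\pi_5(U)$ generates $H^5(S^5;\Z)$. Writing $d\varphi,ds_1,dt$ for the integral generators, we get
\[
\ch(g_1)=\pm\,d\varphi\,\xi_3\,dt,\qquad\ch(g_2)=\pm\,ds_1\,\xi_3\,dt .
\]
Now pull back along the boundary loops \eqref{eq:loops}. By Lemma~\ref{lem:degree}, this sends $d\varphi$ to $d\zeta$ and $\xi_3$ to $\xi_3\pm\xi_2\,d\zeta$. Lemma~\ref{lem:twist} gives
\[
\ch\mathfrak b(g_1)=\pm\,\xi_3\,dt,\qquad\ch\mathfrak b(g_2)=\pm\,\xi_2\,ds_1\,dt .
\]

Let $p_1\colon N\to S^3$ be the projection. Let $p_2\colon N\to\CP^1\wedge S^1=S^3$ be the projection followed by the collapse. The Chern character is injective on the $K$-theory of a product of spheres. Hence $\mathfrak b(g_i)$ is the pull-back of a generator of $\widetilde{KU}(S^4)$ under $p_i\wedge\id\colon N\times S^1\to S^4$. Realification $\widetilde{KU}(S^4)\to\widetilde{KO}(S^4)$ is an isomorphism. So inserting the loop $g_i$ twists the framing of $N$ by the composition of $p_i$ with a generator of $\pi_3(SO)$.

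The map $p_1\wedge p_2$ has degree $\pm1$. By Lemma~\ref{lem:nu}, one of the four values of $\epsilon_\beta$ makes $[N]\in\pi_6^s$ non-zero, and then $[\cm_\beta]\neq0$. The values $\epsilon_\beta$ can be chosen independently for the different $\beta\in S$.
\end{proof}

\subsection{The displacement energy germ}

\begin{proposition}\label{prop:germ}
For small $c$, we have $\ce_L(b)=a+\langle b,\beta_0\rangle$.
\end{proposition}

\begin{proof}
Put $a_b=a+\langle b,\beta_0\rangle$. The deformation of $L$ with small flux $b$ can be taken to be $L_b=\Phi(K_{c,b}\times S^1(a_b))$, where $K_{c,b}$ is a deformation of $K_c$ in $U$. For small $c$, the map $\Phi$ is defined on $U'\times D(3a)$, where $U'$ is a neighbourhood of $K_c$. The circle $S^1(a_b)$ can be displaced inside $D(3a)$ with energy arbitrarily close to $a_b$. Multiplying the Hamiltonian by a cut-off function on $U'$ gives $e(L_b)\leqslant a_b$.

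For the lower bound we use Gromov compactness as $b\to0$. For small $b$, every non-constant $J$-holomorphic disk on $L_b$ of area at most $\frac32a$ is close to one of the disks of Proposition~\ref{prop:disks}. Hence all such disks have Maslov index two. Moreover, there is a point $p\in L_b$, away from the cores, such that all such disks through $p$ have class $\beta_0$ and area $a_b$.

Suppose that a Hamiltonian $H$ with Hofer norm $\|H\|<a_b$ displaces $L_b$. We follow Oh's proof~\cite{Oh} of Chekanov's inequality, adding a point constraint as in the uniruling results of~\cite{BC}. The Hamiltonian defines perturbed Cauchy--Riemann equations for disks $v$ with boundary on $L_b$, depending on a parameter $R\geqslant0$. In the trivial homotopy class, the solutions for $R=0$ are the constants, and there are no solutions for large $R$. In any limit of such solutions, the bubbles have total area at most $\|H\|$.

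After an arbitrarily small perturbation of the Hamiltonian term, the pairs $(R,v)$ with $v(1)=p$ in a class of Maslov index $\mu$ form a manifold of dimension $\mu+1$. For the trivial class this is a one-manifold with a single boundary point. It is therefore non-compact, so disk bubbles occur. Each bubble has Maslov index two, so the main component of the limit has $\mu\leqslant-2$ and cannot satisfy the constraint. Thus a bubble passes through $p$. It has area $a_b$, which contradicts $\|H\|<a_b$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:prod}}
Choose $S$ with $k$ elements and $\epsilon$ as in Proposition~\ref{prop:essential}. Let $L_k$ be the resulting torus, rescaled to size $a$. Properties (1) and (2) were proved in \S\ref{ssec:tori} and Proposition~\ref{prop:germ}. The class $\beta_0$ is essential since $n_{\beta_0}=\pm1$. By Propositions~\ref{prop:disks} and~\ref{prop:essential}, the set of essential classes of $L_k$ is $S\cup\{\beta_0\}$. It has $k+1$ elements, so (3) follows from Proposition~\ref{prop:inv}.

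For the corollary, use a split almost complex structure. The Maslov two moduli spaces of $L'\times L_k$ are $\cm_{\beta'}\times L_k$ and $L'\times\cm_\beta$, which gives the potential. Taking the product with the other factor is an injective map of bordism groups, because passing to the fibre over a point of that factor is a left inverse. So the essential classes of $L'\times L_k$ are those of $L'$ together with those of $L_k$. Their number is finite by Gromov compactness, and it determines $k$. \qed

\subsection{Proof of Theorem~\ref{thm:B}}\label{ssec:proofB}
Write $m=2+r$ with $r\geqslant1$. For $|\alpha|\leqslant1$, put
\[
Y_\alpha=\{2z_1z_2+z_3^2=\alpha\}\subset\C^3,\qquad
P_\alpha=Y_\alpha\cap\{|z_3|=2,\ |z_1|=|z_2|\}.
\]
The quadric $Y=Y_1$ is symplectomorphic to $T^*S^2$, and $P=P_1$ is the monotone Polterovich torus~\cite{AF}. By rescaling, it suffices to prove the theorem when $a$ is the area of the Maslov two disks of $P$.

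We recall these disks for $|\alpha|=1$; compare \cite[\S5]{Aur07} and \cite{LM}. The Maslov index is twice the degree of $z_3$. So for a Maslov two disk, $z_3/2$ is an automorphism of $D$, and $z_1z_2$ has two simple zeros, at $z_3=\pm\sqrt\alpha$. Since $|z_1|=|z_2|$ on the boundary, the disk is determined up to rotation by the set of those zeros at which $z_1$ vanishes. This gives four families, and each evaluates diffeomorphically onto $P_\alpha$. They are regular, because $dz_3$ exhibits the bundle pair as an extension of a line bundle pair of Maslov index two by one of Maslov index zero. The two families $\cm_\pm$ in which $z_1$ vanishes only at $\pm\sqrt\alpha$ have the same boundary class $\beta$. The other two families have two further classes.

\smallskip
\noindent\emph{The two tori.} Let $Q=S^2\times T^r$, so that $T^*Q=Y\times T^*T^r$, and let $K=P\times T^r$. The complex bundle $TY$ is trivial, and its trivializations, even stable ones, are unique up to homotopy because $Y\simeq S^2$. Let $\tau$ be the product trivialization of $T(T^*Q)$. Let $g\colon T^*Q\to SU(2)\subset U(m)$ be the projection to $S^2\times S^1_{s_1}$ followed by a map of degree one.

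The torus $P$ is null-homologous in $Y$, as it bounds a family of disks. So $P\to S^2$ is null-homotopic, and hence so is $g|_K$. After a homotopy we may assume that $g=1$ on $K$.

By the $h$-principle, $\tau$ and $g\tau$ are realized by exact Lagrangian immersions of $Q$ in $\C^m$. Apply Lemma~\ref{lem:thick} to both. Precomposing with a contraction of $T^*Q\times\C$ and postcomposing with a dilation of $\C^n$, we obtain two exact symplectic embeddings into $\C^n$ of any given compact subset of $T^*Q\times\C$. Let $L$ and $L'$ be the two images of $K\times S^1(a)$. Both are monotone of size $a$. Maps $T^2\to U(2)$ are classified by their determinant, so Lemma~\ref{lem:isotopy} gives $L\sim L'\sim T(a)$.

Use the product complex structure on the compact subset, and take this subset so large that disks of area $a$ cannot leave it. Then $L$ and $L'$ have the same moduli spaces, evaluation maps and linearized operators. Hence $W_L=W_{L'}$. Four classes contain disks: three classes with $n_{\beta'}=\pm1$, and the class $\beta$, for which
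\[
\cm_\beta=(\cm_+\sqcup\cm_-)\times T^r\times S^1(a).
\]
We show that $[\cm_\beta]$ is divisible by two for $L$ but not for $L'$. The number of classes whose bordism class is not divisible by two is then three for $L$ and four for $L'$, so that $L\ncong L'$.

\smallskip
\noindent\emph{The class for $L$.} For all $|\alpha|\leqslant1$, the torus $P_\alpha$ lies in the smooth part of $Y_\alpha$. It has coordinates $(\arg z_3,\psi)$ which depend continuously on $\alpha$, defined by
\[
z_1=e^{i\psi}z_3\sqrt{(1-\alpha z_3^{-2})/2}
\]
with the principal branch of the root. Let $\mathbf n$ be the unit normal to $Y_\alpha$ given by the defining equation. Then $G_\alpha=TP_\alpha\oplus\R\mathbf n$ is a family of maps $T^2\to U(3)/O(3)$, parametrized by the disk $|\alpha|\leqslant1$. For $|\alpha|=1$ it is the Gauss map of $P_\alpha$ in the stable trivialization $TY_\alpha\oplus\C\mathbf n=\C^3$.

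Let $\sqrt\alpha=e^{i\pi t}$ with $t\in[0,1]$. The families in which $z_1$ vanishes at $\sqrt\alpha$ form a cobordism from $\cm_+$ to $\cm_-$ over the loop space of $T^2$. Its stable tangent bundle is identified with $\Ind(G_\alpha\circ\pp)$. Contracting the circle $|\alpha|=1$ in the disk identifies this bundle with $\Ind(G_1\circ\pp)$, relative to the two ends. Hence $[\cm_+]=[\cm_-]$, and $[\cm_\beta]$ is divisible by two for $L$.

\smallskip
\noindent\emph{The class for $L'$.} We compute the invariants of $L$ and $L'$ with the trivializations $\tau$ and $g\tau$. Since $g=1$ on $K$, the Gauss maps agree, and we choose the same homotopy to $G_0$ for both. Apply \eqref{eq:cut} to the map $\pi$ which forgets $s_1$. The fibre consists of two circles $N_\pm=\{u_\pm\}\times S^1_{s_1}$, where $u_\pm\in\cm_\pm$. For $L$, their total class in $\pi_1^s=\Z/2$ vanishes by the previous step.

At a disk $u$, the two framings differ by the gauge transformation $g\circ u$. This is homotopic to transport along the loop
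\[
g_t(\zeta)=g\bigl(u(1+t(\zeta-1))\bigr),\qquad t\in[0,1].
\]
Let $d_\pm$ be the degree of $g$ on $u_\pm\times S^1_{s_1}$ relative to the boundary. By Lemma~\ref{lem:twist}, the framing of $N_\pm$ changes by the realification of a class with first Chern number $\pm d_\pm$. So its bordism class changes by $d_\pm\eta$, where $\eta$ generates $\pi_1^s$.

Join the boundaries of $u_+$ and $u_-$ by a homotopy in $P$ to form a sphere in $Y$. The properly embedded line $\{z_1=0,\ z_3=1\}\subset Y$ avoids $P$ and $u_-$, and it meets $u_+$ once transversely. So the sphere generates $H_2(Y)$, and $d_+-d_-=\pm1$. Hence \eqref{eq:cut} sends $[\cm_\beta]$ to $\eta\neq0$ for $L'$, and this class is not divisible by two. \qed

\subsection{Proof of Theorem~\ref{thm:C}}
Fix $k$ and a Darboux ball in the given open set. Choose $a$ small and such that $\omega(\pi_2(X))\subset 2a\Z$. For small enough $a$, the ball contains the tori $L_0,\ldots,L_k$ of size $a$ and the Lagrangian isotopies between them. So they are area-equivalent in $X$, and they satisfy \eqref{eq:periods}.

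For each torus, extend the rescaled structure $J$ of \S\ref{ssec:tori} from the ball to $X$. By the monotonicity lemma, for small $a$ no disk of area at most $\frac32a$ leaves the ball. There are no spheres of such small area. Thus Proposition~\ref{prop:disks} and the proof of Proposition~\ref{prop:germ} hold unchanged in $X$.

It remains to see that the essential classes stay essential. Let $B_\beta$ be a component of the space of disks in the ball, and let $B$ be the component of the space of disks in $X$ which contains it. Restriction to the boundary is a fibration $B\to\cl_\beta$, and $B_\beta\simeq\cl_\beta$ provides a section up to homotopy. The fibre is therefore a single component of $\Omega^2X$, which is $(n+1)$-connected by hypothesis. So the inclusion $B_\beta\to B$ is $(n+1)$-connected, and it induces an isomorphism $\Omega(B_\beta)\to\Omega(B)$.

Hence $L_l$ has exactly $l+1$ essential components in $X$. By Proposition~\ref{prop:inv}, the tori are pairwise distinct. \qed

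\section{Questions and outlook}\label{sec:q}

Our constructions leave three gaps. They say nothing in $\C^3$, they give only a pair of tori for $4\leqslant n\leqslant7$, and in closed manifolds with spheres of positive area they do not give monotone tori.

\begin{question}
Can two area-equivalent monotone tori in $\C^3$ with the same potential be distinct?
\end{question}

\begin{question}
In \S\ref{ssec:proofB} one can use a map $g$ of any degree, and our computation sees only its parity. Do these tori fall into infinitely many classes in $\C^4$?
\end{question}

\begin{question}
Are there distinct monotone tori in $\CP^n$ with the same potential? Which elements of the stable homotopy groups of spheres occur in \eqref{eq:cut}?
\end{question}

\begin{remark}
The hypothesis on homotopy groups in Theorem~\ref{thm:C} has a definite role. A larger space of disks allows more null-bordisms, and its index bundle may kill $\nu^2$. We do not know whether the tori $L_k$ can actually become equivalent in some ambient manifold.
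\end{remark}

\end{document}
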